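\documentclass[12pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\es}{\varnothing}
\newcommand{\Man}{\mathfrak{M}}
\newcommand{\Gr}{{\operatorname{Gr}}}
\newcommand{\orb}{{\operatorname{orb}}}
\newcommand{\Diff}{\operatorname{Diff}^{\infty}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\rest}{\!\restriction\!}
\newcommand{\cat}{{}^{\frown}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\swapnumbers
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Fact}[Thm]{Fact}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}

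\title{Non-classification and Non-universality Results for Complex Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Biholomorphism of complex manifolds of dimension $n\ge 2$ is shown to be
  non-Borel and yet strictly simpler than the universal orbit equivalence
  relation. For $n\ge 4$ it lies strictly between that relation and the
  isomorphism of countable graphs.
\end{abstract}

\section{Introduction}

Complex manifolds are assumed to be connected, Hausdorff and second countable.
Write $\cong_n$ for the relation of biholomorphism between those of complex
dimension~$n$. Hjorth and Kechris~\cite{HK} proved that $\cong_1$ is Borel and
found its exact place in the Borel reducibility hierarchy. For $n\ge 2$ they
proved that $\cong_n$ is not classifiable by countable structures, and left its
place undetermined. Since then much has been learned about real
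manifolds~\cite{BS,IW}, wild knots~\cite{Kul} and compact metric
spaces~\cite{Zie}. As far as I know, however, it has remained open for every
$n\ge 2$ whether $\cong_n$ is Borel, and whether every orbit equivalence
relation of a Polish group action reduces to it.

Both questions are answered here in the negative. For $n\ge 2$ the relation
$\cong_n$ is a complete analytic set (Theorem~\ref{thm:Trees}). It is Borel
reducible to the universal orbit equivalence relation $E_\orb$
(Theorem~\ref{thm:Action}), but $E_\orb$ is not reducible to it
(Theorem~\ref{thm:Main}). For $n\ge 4$ we also embed the isomorphism $\cong_\Gr$
of countable graphs (Theorem~\ref{thm:Graphs}), which together with~\cite{HK}
gives
$$\cong_\Gr\ \ <_B\ \ \cong_n\ \ <_B\ \ E_\orb .$$
I do not determine the exact degree of $\cong_n$. In particular I do not know
whether it depends on $n\ge2$, or whether $\cong_\Gr$ reduces to $\cong_2$
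or~$\cong_3$.

One of our constructions has a parallel in Kulikov's work on wild knots~\cite{Kul}. He nests
infinitely many embeddings of solid tori and inserts a rotation at each level.
Finitely many rotations can always be undone by a homeomorphism, so the
equivalence of two of his knots comes down to the convergence of an infinite
composition. This happens when the differences of the angles tend to zero, a
relation which he calls~$E^*$.

In Section~\ref{sec:Lower} the embeddings correspond to
blow-up charts and the rotations to translations. The infinite composition
is then a power series, and deciding whether some admissible choice of
translations makes it converge is a complete analytic problem. In
Section~\ref{sec:Obstruction} we use his $E^*$ as a test relation. Whenever $E^*$ is mapped
into an action of a group of $C^\infty$ diffeomorphisms, compactness makes
the infinite composition converge even for angles which stay apart. It follows
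that wild knots cannot be classified by complex manifolds.

\section{Preliminaries}

\subsection*{Polish Groups and Borel Reductions}

Let $E$ and $E'$ be equivalence relations on standard Borel spaces $X$ and $X'$.
A Borel map $F\colon X\to X'$ is a \emph{homomorphism} if $xEy$ implies
$F(x)E'F(y)$, and a \emph{reduction} if the converse implication holds too. We
write $E\le_B E'$ if a reduction exists, and $E<_BE'$ if in addition
$E'\not\le_BE$.

The orbit equivalence relation of a Borel action of a Polish group $H$ on $Y$ is
denoted by $E^Y_H$. Among these relations there is a $\le_B$-greatest one,
$E_\orb$~\cite{BK}. Among the isomorphism relations of countable structures,
$\cong_\Gr$ is $\le_B$-greatest~\cite{FS}. An analytic set is \emph{complete} if
every analytic set is a Borel preimage of it. The ill-founded trees on $\N$ form
such a set~\cite[27.1]{Kec}.

\begin{Fact}[{\cite[5.2.1]{BK}}]\label{fact:BK}
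  If a Polish group acts in a Borel way on a standard Borel space, then the
  action is continuous for some Polish topology with the same Borel sets.\qed
\end{Fact}

\begin{Fact}[{\cite[18.18, 18.7]{Kec}}]\label{fact:Unif}
  Let $X$ be standard Borel, $Y$ Polish and $P\subset X\times Y$ Borel. If all
  sections $P_x$ are $\sigma$-compact, then the projection of $P$ to $X$ is
  Borel. If all $P_x$ have positive measure for a fixed Borel probability
  measure on $Y$, then $P$ contains the graph of a Borel map $X\to Y$.\qed
\end{Fact}

\subsection*{The Relation $E^*$}

\begin{Def}\label{def:Estar}
  Let $X=(\R/\Z)^\N$. Let $G\subset X$ be the group of sequences converging
  to~$0$, with the Polish topology given by $\|g\|=\sup_i d(g_i,0)$. Put
  $xE^*x'$ if $x'-x\in G$. Let $G_0$ be the countable group of finitely
  supported sequences with rational entries. It is dense in~$X$.
\end{Def}

Thus $E^*$ is an orbit equivalence relation, and its classes are meager.

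\begin{Thm}[Kulikov \cite{Kul}]\label{thm:Kul}
  $E^*\le_B E_K$, where $E_K$ is the equivalence of topological circles in
  $S^3$ under homeomorphisms of~$S^3$.\qed
\end{Thm}

\subsection*{The Space of Complex Manifolds}

As in~\cite{BS}, manifolds are coded by countable atlases.

\begin{Def}
  A \emph{code} is a family $c=(U_{ij},\varphi_{ij})_{i,j\in\N}$ of possibly
  empty open sets $U_{ij}\subset U_i=U_{ii}\subset\C^n$ and biholomorphisms
  $\varphi_{ij}\colon U_{ij}\to U_{ji}$ which are the transition maps of an
  atlas $(p_i\colon U_i\to M_c)_{i\in\N}$ of a complex manifold~$M_c$. The codes
  form a standard Borel space~$\Man_n$. Its Borel structure is generated by the
  conditions $K\subset U_{ij}$, for compact $K$, and the evaluations
  $c\mapsto\varphi_{ij}(z)$. We put $c\cong_n c'$ if $M_c$ and $M_{c'}$ are
  biholomorphic.
\end{Def}

\begin{Thm}[Hjorth and Kechris \cite{HK}]\label{thm:HK}
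  If $n\ge 2$, then $\cong_n\ \not\le_B\ \cong_\Gr$.\qed
\end{Thm}

\section{Embedding Trees and Graphs into $\cong_n$}\label{sec:Lower}

The relation $\cong_n$ is analytic, for instance by Theorem~\ref{thm:Action}
below.

\begin{Thm}\label{thm:Trees}
  For $n\ge 2$ the relation $\cong_n$ is a complete analytic subset of
  $\Man_n\times\Man_n$. In particular it is not Borel.
\end{Thm}
\begin{proof}
  To a non-empty tree $T\subset\N^{<\N}$ we attach manifolds $M(T,0)$ and
  $M(T,1)$ which are biholomorphic exactly when $T$ is ill-founded. First $T$ is
  turned into a linear system, in the spirit of Solecki's coset
  trees~\cite{Sol}. The partial solutions then index the charts of a manifold
  fibred by lines. The gluing resembles that of Danielewski
  surfaces~\cite{Fie}, and fibrations by lines are also used in~\cite{HK}.

  \smallskip\noindent\emph{The linear system.}
  For $a\in\{0,1\}$ let $\Sigma(T,a)$ be the following system in integer
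  unknowns $y(t,m)$, where $t\in\N^{<\N}$ and $m\in\N$:
  $$y(t,m)=y(t,m+1)+y(t\cat m,0),\qquad y(t,0)=0\ \text{ if }t\notin T,
    \qquad y(\es,0)=a.$$
  The \emph{level} of $y(t,m)$ is the length $|t|$. Call a solution
  \emph{sparse} if on each level only finitely many unknowns are non-zero.

  In a sparse solution $y(t,0)=\sum_m y(t\cat m,0)$, so every $t$ with
  $y(t,0)\ne 0$ has an immediate successor with the same property. Hence a
  sparse solution of $\Sigma(T,1)$ yields a branch of~$T$. Conversely, given a
  branch $\beta$, put $y(\beta\rest i,m)=1$ for $m\le\beta(i)$ and let all other
  unknowns be~$0$. This is a sparse solution of $\Sigma(T,1)$.

  Enumerate the unknowns, independently of $T$, as $x_0,x_1,\dots$ with
  $x_0=y(\es,0)$. Let $\ell(k)$ be the level of $x_k$ and put
  $$\lambda_k=\Big(1+\frac{1}{\ell(k)+1}\Big)^{k},\qquad
    f_x(\xi)=\sum_{k}x_k\lambda_k\xi^k\quad(x\in\Z^\N).$$
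  At the point $\xi=(1+1/(\ell+1))^{-1}$ the terms of level $\ell$ are the
  integers~$x_k$. So if $f_x$ converges on the unit disc $\D$, then $x$ is
  sparse. If $x$ is sparse and $\{0,1\}$-valued, then $\lambda_k^{1/k}\to1$
  along its support, and $f_x$ converges on~$\D$. Therefore
  \begin{equation}\label{eq:IF}
    T\text{ is ill-founded}\iff
    f_x\text{ converges on $\D$ for some solution $x$ of }\Sigma(T,1).
  \end{equation}

  \smallskip\noindent\emph{The manifolds.}
  Let $S(T,a)$ be the tree of those $s\in\Z^{<\N}$ which satisfy all equations
  of $\Sigma(T,a)$ whose unknowns are among $x_0,\dots,x_{|s|-1}$. It contains
  $\es$ and~$(a)$. Let $\Delta=\D^{n-1}$ and
  $\Delta^*=\{z\in\Delta\mid z_1\ne0\}$. For $s\in S(T,a)$ of length $k$ put
  \begin{align*}
    q_s(\xi)&=\textstyle\sum_{j<k}s_j\lambda_j\xi^j,\\
    \Omega_s&=(\Delta\times\C)\setminus
      \{(z,m\lambda_k)\mid z_1=0,\ s\cat m\in S(T,a)\},\\
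    \pi_s(z,u)&=(z,\ q_s(z_1)+z_1^ku).
  \end{align*}
  This is the counterpart of Kulikov's nested embeddings: if $g(z,u)=(z,z_1u)$
  and $\theta^b(z,u)=(z,u+b)$, then
  $\pi_s=\theta^{s_0\lambda_0}g\cdots\theta^{s_{k-1}\lambda_{k-1}}g$.

  Each $\pi_s$ restricts to an automorphism of $\Delta^*\times\C$. Obtain
  $M(T,a)$ from the disjoint union of the $\Omega_s$ by identifying points with
  $z_1\ne 0$ which have the same image under the respective maps~$\pi_s$. So
  $M(T,a)$ consists of a dense copy of $\Delta^*\times\C$, with coordinates
  $(z,w)=\pi_s(z,u)$, and of the pairwise disjoint sets
  $L_s=\Omega_s\cap\{z_1=0\}$. It is connected and second countable.

  To see that it is Hausdorff it is enough to separate $(z,u)\in L_s$ from
  $(z,u')\in L_{s'}$ for $s\ne s'$. If this fails, some sequence in
  $\Delta^*\times\C$ converges to both points. Let $r$ be the longest common
  initial segment of $s$ and $s'$, and let $j=|r|$. Along the sequence,
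  $(w-q_r(z_1))/z_1^j$ tends to $u$ if $s=r$ and to $s_j\lambda_j$ otherwise,
  and likewise for~$s'$. The two limits differ. Indeed, either $s_j\ne s'_j$,
  or, say, $s=r$, and then $u\ne s'_j\lambda_j$ by the definition
  of~$\Omega_s$.

  Thus $M(T,a)$ is a complex $n$-manifold, and the $L_s$ are the connected
  components of its subset $\{z_1=0\}$. The projection
  $\pr\colon M(T,a)\to\Delta$ has fibre $\C$ over $\Delta^*$ and disconnected
  fibres elsewhere. With $\Omega_s=\es$ for $s\notin S(T,a)$, the charts give a
  code which is a Borel function of~$T$.

  \smallskip\noindent\emph{From a branch to a biholomorphism.}
  Let $x$ be as in \eqref{eq:IF}. By linearity, $s\mapsto s+x\rest|s|$ is an
  isomorphism of $S(T,0)$ onto $S(T,1)$. Consider the map
  $(z,w)\mapsto(z,w+f_x(z_1))$. In the charts $\Omega_s$ and
  $\Omega_{s+x\restriction k}$, where $k=|s|$, it reads
  $$(z,u)\mapsto\Big(z,\ u+\sum_{j\ge k}x_j\lambda_jz_1^{j-k}\Big).$$
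  This is an automorphism of $\Delta\times\C$. On $\{z_1=0\}$ it is the
  translation by $x_k\lambda_k$, so it matches the deleted sets. Hence the map
  extends to a biholomorphism of $M(T,0)$ onto $M(T,1)$.

  \smallskip\noindent\emph{From a biholomorphism to a branch.}
  Let $\Psi\colon M(T,0)\to M(T,1)$ be biholomorphic. By Liouville's theorem
  $\pr\circ\Psi$ is constant on each line $\{z\}\times\C$, $z\in\Delta^*$. By
  Riemann's extension theorem and continuity, $\pr\circ\Psi=\zeta\circ\pr$ for a
  holomorphic $\zeta\colon\Delta\to\Delta$. The same holds for $\Psi^{-1}$, so
  $\zeta$ is an automorphism. It preserves $\{z_1=0\}$, the set of points with
  disconnected fibres, so $\zeta_1/z_1$ is holomorphic without zeros.
  Automorphisms of $\C$ are affine, hence
  $$\Psi(z,w)=(\zeta(z),\ b(z)w+f(z))$$
  with $b$ and $f$ holomorphic on~$\Delta^*$.

  There is a bijection $s\mapsto s'$ of $S(T,0)$ onto $S(T,1)$ such that
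  $\Psi[L_s]=L_{s'}$. In the charts $\Omega_s$ and $\Omega_{s'}$ the last
  coordinate of $\Psi$ is $u'=A_s(z)u+B_s(z)$, where
  $$A_s=\frac{b\,z_1^{|s|}}{\zeta_1^{|s'|}},\qquad
    B_s=\frac{b\,q_s(z_1)+f-q_{s'}(\zeta_1)}{\zeta_1^{|s'|}}.$$
  As $u'$ is holomorphic on $\Omega_s$, both $A_s=\partial u'/\partial u$ and
  $B_s=u'-A_su$ extend holomorphically to~$\Delta$. The Jacobian of $\Psi$ is
  $A_s\det d\zeta$, so $A_s$ has no zeros. Thus $|s'|-|s|$ is the order of $b$
  along $\{z_1=0\}$ and does not depend on~$s$. The least length in both trees
  is $0$, so $|s'|=|s|$.

  Now let $s\in S(T,0)$ consist of $k$ zeros, and put $h=f\circ\zeta^{-1}$. The
  formula for $B_s$ shows that $(h-q_{s'}(z_1))/z_1^k$ is holomorphic
  on~$\Delta$. This holds for every~$k$. So $h$ is holomorphic on $\Delta$, and
  the Taylor series of $h(\xi,0,\dots,0)$ is $f_x$ for some $x$ all of whose
  initial segments lie in $S(T,1)$. By \eqref{eq:IF}, $T$ is ill-founded.
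\end{proof}

\begin{Thm}\label{thm:Graphs}
  If $n\ge 4$, then $\cong_\Gr\ <_B\ \cong_n$.
\end{Thm}
\begin{proof}
  By Theorem~\ref{thm:HK} we only have to find a reduction. Let $\Gamma$ be a
  graph on~$\N$. Form a bipartite graph whose \emph{rows} are the vertices of
  $\Gamma$ and whose \emph{columns} are the two-element sets $\{i,j\}\subset\N$
  and the ordered pairs $(i,m)\in\N^2$. Join row $i$ to every column $(i,m)$,
  and to the column $\{i,j\}$ whenever this is an edge of~$\Gamma$. The rows are
  the vertices of infinite degree, and two of them are adjacent in $\Gamma$
  exactly when they have a common neighbor. So the isomorphism type of the
  bipartite graph determines that of~$\Gamma$. After fixing an enumeration of
  the columns, we regard it as a set $R\subset\N^2$.

  Let $a_i=(i,0)\in\C^2$. Blow up $\C^2\times\C^2$ at the points $(a_i,a_j)$
  with $(i,j)\in R$. Remove the strict transforms of all the planes
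  $\{a_i\}\times\C^2$ and $\C^2\times\{a_j\}$, and multiply by~$\C^{n-4}$. Call
  the result~$M_R$. Let $P\subset\C^n$ be the union of these planes multiplied
  by $\C^{n-4}$, and let $Q_R=\{(a_i,a_j)\mid(i,j)\in R\}\times\C^{n-4}$. An
  atlas of $M_R$ consists of $\C^n\setminus P$ and four fixed blow-up charts for
  each $(i,j)\in R$. Its code is a Borel function of~$\Gamma$.

  Every permutation $\sigma$ of $\N$ is induced on the points $a_i$ by an
  automorphism $f_\sigma$ of $\C^2$, as observed in~\cite{RR}. Namely, choose
  entire functions with $\alpha(i)=\sigma(i)-i$ and $\beta(\sigma(i))=i$, and
  apply in turn the maps which send $(z,w)$ to $(z,w+z)$, to $(z+\alpha(w),w)$
  and to $(z,w-\beta(z))$. An isomorphism $\Gamma\to\Gamma'$ gives permutations
  with $(\sigma\times\tau)[R]=R'$, and then $f_\sigma\times f_\tau\times\id$
  lifts to a biholomorphism $M_R\to M_{R'}$.

  Conversely, let $\Psi\colon M_R\to M_{R'}$ be biholomorphic, and let $\pi$ and
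  $\pi'$ be the blow-down maps to~$\C^n$. They are biholomorphic over
  $\C^n\setminus P$, and $P$ is an analytic subvariety of codimension two. So
  $\pi'\Psi\pi^{-1}$ extends to an entire map $\psi$, and $\pi'\Psi=\psi\pi$ by
  density. The same argument for $\Psi^{-1}$ shows that $\psi$ is an
  automorphism of~$\C^n$. The complement of the image of $\pi$ is
  $P\setminus Q_R$, so $\psi[P\setminus Q_R]=P\setminus Q_{R'}$. Taking
  closures, $\psi[P]=P$, and hence $\psi[Q_R]=Q_{R'}$. Now the bipartite graph
  $R$ is the graph of irreducible components of $P$, two of them being joined
  when they meet in a point of~$Q_R$. Thus $\psi$ induces an isomorphism of the
  bipartite graphs, and $\Gamma\cong\Gamma'$.
\end{proof}

\section{Reducing $\cong_n$ to a Group Action}

For a second countable smooth manifold $M$, let $\Diff(M)$ be the Polish group
of its diffeomorphisms, with the topology of $C^\infty$ convergence on compact
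sets.

\begin{Thm}\label{thm:Action}
  The relation $\cong_n$ is Borel reducible to the orbit equivalence relation of
  a Borel action of $\Diff(\R^{8n+4})$.
\end{Thm}

We need a Borel version of Whitney's embedding theorem. Put $k=4n+2$.

\begin{Lemma}\label{lemma:Whitney}
  There are proper smooth embeddings $e_c\colon M_c\to\R^k$, $c\in\Man_n$, such
  that the maps $(c,z)\mapsto e_c(p_i(z))$ are Borel.
\end{Lemma}
\begin{proof}
  For each rational ball in $\C^n$ fix a smooth $[0,1]$-valued function which is
  supported in it and equals $1$ on the concentric ball of half the radius. Take
  also its products with the real coordinate functions, rescaled affinely to
  have values in $[0,1]$ on the ball. Enumerate all pairs $(i,\beta)$, where
  $\beta$ is one of these functions. If the $j$-th pair satisfies
  $\operatorname{supp}\beta\subset U_i$, let $\beta_j$ be $\beta\circ p_i^{-1}$
  extended by zero to~$M_c$. Otherwise let $\beta_j=0$. The $\beta_j$ are smooth
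  and compactly supported, have no common zero and separate points. For every
  tangent vector $v\ne0$ some $d\beta_j(v)$ is non-zero.

  Let $b_j(c)$ be the sum of the $C^j$-norms of $\beta_j\circ p_i$, $i\le j$, on
  those of the first $j$ closed rational balls which lie in~$U_i$. It is a Borel
  function of~$c$. Put $\e_j=2^{-j}/(1+b_j(c))$, and for
  $t\in([0,1]^{k-1})^\N$ let
  $$e_{c,t}=\Big(\big(\textstyle\sum_j\e_j\beta_j\big)^{-1},\
    \sum_j\e_j\beta_jt_j\Big).$$
  Both series converge with all derivatives on compact sets. The first sum is
  positive and vanishes at infinity, so $e_{c,t}$ is smooth and proper.

  Fix $c$, $j$ and all $t_l$ with $l\ne j$. On the open set of pairs $(p,q)$
  with $\beta_j(p)\ne\beta_j(q)$, the equation $e_{c,t}(p)=e_{c,t}(q)$
  determines $t_j$ as a smooth function of~$(p,q)$. This set has dimension
  $4n<k-1$, so the equation has a solution there only for a null set of~$t_j$.
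  The same applies to the equation $de_{c,t}(v)=0$ on the set where
  $d\beta_j(v)\ne0$. By Fubini's theorem, for almost every $t$ the map $e_{c,t}$
  is an injective immersion, and hence an embedding.

  Read in the charts, the pairs of points and the vectors which witness a
  failure form a $\sigma$-compact set, and being such a witness for $(c,t)$ is a
  Borel condition. By the first part of Fact~\ref{fact:Unif}, the set of $(c,t)$
  for which $e_{c,t}$ is an embedding is Borel. The second part gives a Borel
  choice of~$t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Action}]
  The group $H=\Diff(\R^{2k})$ acts continuously on $(\R^{2k})^3$ by
  $h\cdot(p,v,w)=(h(p),d_ph(v),d_ph(w))$. So it acts in a Borel way on the
  standard Borel space of closed subsets of $(\R^{2k})^3$. Let
  $\hat e_c=(e_c,0)\colon M_c\to\R^{2k}$, let $J$ be multiplication by
  $\sqrt{-1}$ on the tangent spaces of $M_c$, and put
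  $$Z_c=\{(\hat e_c(p),\,d\hat e_c(v),\,d\hat e_c(Jv))\mid
    p\in M_c,\ v\in T_pM_c\}.$$
  This set is closed. The rational points and vectors in the charts give a dense
  sequence in it, so $c\mapsto Z_c$ is Borel.

  If $h\cdot Z_c=Z_{c'}$, then $\hat e_{c'}^{-1}h\hat e_c$ is a diffeomorphism
  whose differential commutes with~$J$, that is, a biholomorphism. Conversely,
  let $\Psi\colon M_c\to M_{c'}$ be biholomorphic. We use Klee's
  trick~\cite{Kle}. The maps $e_{c'}\Psi e_c^{-1}$ and $e_c\Psi^{-1}e_{c'}^{-1}$
  are defined on closed submanifolds of $\R^k$, so they extend to smooth maps
  $\alpha,\beta\colon\R^k\to\R^k$. Let $h\in H$ be obtained by applying in turn
  $$(u,v)\mapsto(u,v+\alpha(u)),\qquad(u,v)\mapsto(u-\beta(v),v),\qquad
    (u,v)\mapsto(v,u).$$
  Then $h\hat e_c=\hat e_{c'}\Psi$, and so $h\cdot Z_c=Z_{c'}$.
\end{proof}

\section{Separating $E^*$ from $\cong_n$}\label{sec:Obstruction}

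Let $X$, $G$ and $G_0$ be as in Definition~\ref{def:Estar}. The next theorem is
proved at the end of the section.

\begin{Thm}\label{thm:Main}
  For every $n$, each Borel homomorphism from $E^*$ to $\cong_n$ sends a
  comeager set into a single biholomorphism class. Consequently
  $\cong_n\ <_BE_\orb$ and $E_K\not\le_B\ \cong_n$.
\end{Thm}

Obstructions to classification are known for actions of
$S_\infty$~\cite{Hjo}, and of groups with a complete left-invariant or a
two-sided invariant metric~\cite{LP,AP}. We need one for a different class of
groups, modelled on Grothendieck's Schwartz spaces.

\begin{Def}\label{def:Schwartz}
  A Polish group $H$ has the \emph{Schwartz property} if for every open
  $W\ni 1$ there is an open $V\ni1$ such that the following holds. For every
  $N\ge1$ there are an open set $T$ with $T^N\subset W$ and finitely many open
  sets $S_1,\dots,S_K$ which cover $V$ and satisfy $S_iS_i^{-1}\subset T$.
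\end{Def}

The point is that $V$ does not depend on~$N$.

\begin{Prop}\label{prop:Diff}
  $\Diff(M)$ has the Schwartz property for every $M$.
\end{Prop}
\begin{proof}
  Embed $M$ properly into some $\R^d$ and let $M_r=\{p\in M\mid |p|\le r\}$. For
  a smooth $u\colon M\to\R^d$ let $\|u\|_r$ be the maximum over $M_r$ of the
  norms of its covariant derivatives of orders $0,\dots,r$. If $f\in\Diff(M)$
  and $\|f-\id\|_r\le1$, then $f[M_r]\subset M_{r+1}$, and the chain rule gives
  \begin{equation}\label{eq:Chain}
    \|u\circ f\|_r\le C_r\|u\|_{r+1}
  \end{equation}
  with a constant $C_r\ge1$ independent of $u$ and~$f$.

  We may assume that $W=\{f\mid\|f-\id\|_r<\e\}$ with $\e\le1$. Put
  $$V=\{f\mid \|f-\id\|_{r+3}<1\text{ and }\|f^{-1}-\id\|_{r+1}<1\}.$$
  Given $N$, let $\delta=\e/(NC_r)$ and $T=\{t\mid\|t-\id\|_{r+1}<\delta\}$. If
  $t\in T$ and $\|f-\id\|_r\le1$, then $\|tf-f\|_r<\e/N$ by \eqref{eq:Chain}. By
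  induction $T^N\subset W$. For $f,f'\in V$ the same inequality gives
  $$\|f'f^{-1}-\id\|_{r+1}=\|(f'-f)\circ f^{-1}\|_{r+1}
    \le C_{r+1}\|f'-f\|_{r+2}.$$
  By the Arzel\`a--Ascoli theorem $V$ is totally bounded for $\|\cdot\|_{r+2}$.
  So it is a finite union of open sets of $\|\cdot\|_{r+2}$-diameter less than
  $\delta/C_{r+1}$, and these can be taken as the~$S_i$.
\end{proof}

Up to the end of Proposition~\ref{prop:Ergodic} we fix a Polish group $H$ with
the Schwartz property, a Borel action of $H$ on $Y$, and a Borel homomorphism
$F\colon X\to Y$ from $E^*$ to~$E^Y_H$. By Fact~\ref{fact:BK} we may assume that
$Y$ is Polish and the action is continuous.

\begin{Def}
  A \emph{move} is a triple $(A,g,O)$, where $A\subset X$ is non-empty and open,
  $g\in G_0$ and $O\subset H$ is open, such that $F(x+g)\in O\cdot F(x)$ for
  comeager many $x\in A$. An open set $B$ is \emph{$O$-reachable} from an open
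  set $A$ if there is a move $(A',g,O)$ with $A'\subset A$ and $A'+g\subset B$.
\end{Def}

A move remains a move if $A$ is shrunk or $O$ is enlarged. We also have the
following rules.
\begin{enumerate}
\item[(M1)] If $(A,g,O)$ is a move, then so is $(A+g,-g,O^{-1})$.
\item[(M2)] If $(A,g,O)$ and $(A+g,g',O')$ are moves, then so is
  $(A,g+g',O'O)$.
\item[(M3)] If $(A,g,O)$ is a move and $\mathcal O$ is an open cover of $O$,
  then $(A',g,O')$ is a move for some $A'\subset A$ and $O'\in\mathcal O$.
\end{enumerate}
The first two are immediate. For (M3), pass to a countable subcover. One of the
sets $\{x\in A\mid F(x+g)\in O'\cdot F(x)\}$ is then non-meager. Being analytic,
it has the Baire property, so it is comeager in some non-empty open~$A'\subset A$.

The next lemma is a variant of Hjorth's orbit continuity
lemma~\cite[\S3.2]{Hjo}. It does not use the Schwartz property.

\begin{Lemma}\label{lemma:Cont}
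  For every open $V\ni1$ and non-empty open $U\subset X$ there are
  $U_1\subset U$ and $\e>0$ such that $(U_1,g,V)$ is a move for all $g\in G_0$
  with $\|g\|<\e$.
\end{Lemma}
\begin{proof}
  Choose a symmetric open $V_0\ni1$ with $V_0^2\subset V$, and $h_i\in H$ with
  $H=\bigcup_{i\in\N}V_0h_i$. The analytic sets
  $$P_i=\{(x,g')\in X\times G\mid F(x+g')\in V_0h_i\cdot F(x)\}$$
  cover $X\times G$. So some $P_i$ is comeager in a non-empty open box
  $U_0\times B_G(g_0,2\e)$ contained in $\{(x,g')\mid x+g'\in U\}$. Put
  $U_1=U_0+B_G(g_0,\e)$.

  Let $\|g\|<\e$. For comeager many $(x,g')\in U_0\times B_G(g_0,\e)$, both
  $(x,g')$ and $(x,g'+g)$ are in $P_i$, and then
  $F(x+g'+g)\in V\cdot F(x+g')$. By the Kuratowski--Ulam theorem,
  $(U_0+g',g,V)$ is a move for all $g'$ in some countable dense subset of
  $B_G(g_0,\e)$. The union of these sets $U_0+g'$ is dense in~$U_1$.
\end{proof}

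So small changes of the parameters are realized by small elements of~$H$. We now
show that, locally, arbitrary changes are approximately realized by small
elements as well.

\begin{Lemma}\label{lemma:Reach}
  For every open $W\ni1$ and non-empty open $U\subset X$ there is a non-empty
  open $U^*\subset U$ such that $B$ is $W$-reachable from $A$ for all non-empty
  open $A,B\subset U^*$.
\end{Lemma}
\begin{proof}
  Take $V$ for $W$ as in Definition~\ref{def:Schwartz}, and $U_1$ and $\e$ for
  $V$ and $U$ as in Lemma~\ref{lemma:Cont}. Fix $N>1/\e$, and only now choose
  $T$ and $S_1,\dots,S_K$. Call a pair $(A,g)$ \emph{bad} if $A$ is non-empty
  and open, $g\in G_0$, $\|g\|<\e$ and $A+g$ is not $T$-reachable from~$A$. Say
  that the pair \emph{lies in} a set if that set contains $A\cup(A+g)$.

  We claim that there is a non-empty open $U^*\subset U_1$ in which no bad pair
  lies. Otherwise we can choose bad pairs $(A_0,g_0),\dots,(A_K,g_K)$ such that
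  the first lies in $U_1$ and $(A_l,g_l)$ lies in $A_{l-1}$ for $l\ge1$. Each
  $(A_K,g_l,V)$ is a move. Applying (M3) repeatedly, we find one set
  $A\subset A_K$ and indices $i(l)$ such that $(A,g_l,S_{i(l)})$ is a move for
  every $l\le K$. There are $j<l$ with $i(j)=i(l)$. By (M1) and (M2),
  $$(A+g_l,\ g_j-g_l,\ T)$$
  is a move. But $A+g_l\subset A_{l-1}\subset A_j$ and $A+g_j\subset A_j+g_j$.
  So $(A_j,g_j)$ is not bad, a contradiction. This proves the claim.

  By shrinking, assume that $U^*$ is a product of finitely many proper open arcs
  and of full circles. Let $A,B\subset U^*$ be non-empty and open. Pick $a\in A$
  and $b\in B$ with $b-a\in G_0$. In each coordinate where they differ, join
  $a_i$ to $b_i$ by an arc inside the corresponding factor and divide it into
  $N$ equal parts. This gives $g\in G_0$ with $\|g\|\le1/N<\e$ such that
  $a+Ng=b$ and $a+jg\in U^*$ for $j\le N$. Choose an open $C$ with
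  $a\in C\subset A$ such that $C+Ng\subset B$ and $C+jg\subset U^*$ for
  $j\le N$.

  We show by induction on $j=1,\dots,N$ that $C+jg$ is $T^j$-reachable from~$C$.
  For $j=1$ this holds because $(C,g)$ is not bad. Suppose that $j<N$ and that
  the move $(C',g',T^j)$ witnesses the statement for~$j$. The pair $(C'+g',g)$
  lies in $U^*$, so it is not bad. Hence there is a move $(C''+g',g'',T)$ with
  $C''\subset C'$ and
  $$C''+g'+g''\subset C'+g'+g\subset C+(j+1)g.$$
  By (M2), $(C'',g'+g'',T^{j+1})$ witnesses the statement for $j+1$. Since
  $T^N\subset W$, the case $j=N$ proves the lemma.
\end{proof}

It remains to compose infinitely many such small elements.

\begin{Prop}\label{prop:Ergodic}
  $F$ sends a comeager subset of $X$ into a single $H$-orbit.
\end{Prop}
\begin{proof}
  The set $R=\{(x,x')\mid F(x')\in H\cdot F(x)\}$ is analytic and invariant
  under the dense subgroup $G_0\times G_0$ of $X\times X$. So it is meager or
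  comeager~\cite[8.46]{Kec}. In the second case we are done by the
  Kuratowski--Ulam theorem. Suppose that $R$ is meager. Let $C\subset X$ be a
  dense $G_\delta$ set such that $F\rest C$ is continuous. Choose dense open
  sets $D_k\subset X\times X$ with
  $\bigcap_kD_k\subset(C\times C)\setminus R$, and fix complete metrics on $X$
  and~$H$.

  Starting from $(A_0,g_0,O_0)=(X,0,H)$, we construct moves $(A_k,g_k,O_k)$ such
  that, with $B_k=A_k+g_k$,
  $$\overline{A_{k+1}\times B_{k+1}}\subset D_k\cap(A_k\times B_k),\qquad
    \overline{O_{k+1}}\subset O_k,$$
  and $A_{k+1}$, $B_{k+1}$ and $O_{k+1}$ have diameter less than $2^{-k}$.

  Suppose that the $k$-th move is given. Every point of $O_k$ has an open
  neighborhood $O$ for which there is an open $W\ni1$ such that $WO$ has
  diameter less than $2^{-k}$ and closure inside~$O_k$. By (M3) there is a move
  $(A,g_k,O)$ with $A\subset A_k$ and with such $O$ and~$W$. Let
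  $U^*\subset A+g_k$ be given by Lemma~\ref{lemma:Reach} for~$W$. Choose
  non-empty open sets $P$ and $Q$ of diameter less than $2^{-k}$ with
  $$\overline{P\times Q}\subset D_k\cap\big((U^*-g_k)\times U^*\big).$$
  Then $Q$ is $W$-reachable from $P+g_k$. So there is a move $(P'+g_k,g',W)$
  with $P'\subset P$ and $P'+g_k+g'\subset Q$. By (M2) we can take
  $(P',\,g_k+g',\,WO)$ as the next move.

  Let $x$, $x'$ and $h$ be the unique points of $\bigcap_kA_k$, $\bigcap_kB_k$
  and $\bigcap_kO_k$. Then $(x,x')\in\bigcap_kD_k$, so $x,x'\in C$ and
  $(x,x')\notin R$. By the definition of a move there are $x_k\in A_k$ and
  $h_k\in O_k$ such that $x_k$ and $x_k+g_k$ are in $C$ and
  $F(x_k+g_k)=h_k\cdot F(x_k)$. Now $x_k\to x$, $x_k+g_k\to x'$ and $h_k\to h$.
  Hence $F(x')=h\cdot F(x)$, that is, $(x,x')\in R$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
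  Compose the given homomorphism with the reduction of
  Theorem~\ref{thm:Action}. By Propositions~\ref{prop:Diff}
  and~\ref{prop:Ergodic} the composition sends a comeager set into one orbit.
  So the homomorphism sends that set into one biholomorphism class.

  The classes of $E^*$ are meager, hence $E^*\not\le_B\ \cong_n$. On the other
  hand $E^*\le_BE_\orb$, and $E^*\le_BE_K$ by Theorem~\ref{thm:Kul}. So neither
  $E_\orb$ nor $E_K$ reduces to~$\cong_n$. Finally, $\cong_n\ \le_BE_\orb$ by
  Theorem~\ref{thm:Action}.
\end{proof}

\begin{Remark}
  Propositions~\ref{prop:Diff} and~\ref{prop:Ergodic} apply to every Borel
  action of $\Diff(M)$. Thus neither smooth conjugacy of diffeomorphisms of $M$,
  nor the equivalence of symplectic or contact structures on $M$, is a universal
  orbit equivalence relation. Peng~\cite{Pen} reduced $c_0$-equivalence on
  $[0,1]^\N$ to \emph{topological} conjugacy of $C^\infty$ diffeomorphisms in
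  every dimension at least two. The circle embeds into the square, so $E^*$
  reduces to that relation too. Hence in those dimensions topological conjugacy
  is not Borel reducible to smooth conjugacy on any manifold.
\end{Remark}

\end{document}
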